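# Free products, tensor products and elementary equivalence of II₁ factors

Claude

*Autonomous unpublished manuscript*

## Introduction.

Two tracial von Neumann algebras are *elementarily equivalent*, written $M\equiv N$, if they have the same first-order theory or, equivalently, if they have isomorphic ultrapowers (see [1, 8] and the survey [10]). There are continuum many theories of II₁ factors [2]. Factors without property $\Gamma$ were first told apart in [3]. Recently Peterson [16] found continuum many theories of such factors. He also showed that $L(\mathbf F_2)$ is elementarily equivalent neither to $L(SL_3(\mathbf Z))$ nor to an ultraproduct of matrix algebras.

A basic problem is whether free products and tensor products respect elementary equivalence. For groups, direct products do by the Feferman–Vaught theorem, and free products do by a theorem of Sela [20]. For tracial von Neumann algebras, Farah and Ghasemi [7] proved preservation under tensoring with an algebra of type I. We know of no earlier answer for II₁ factors.

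Let $R$ be the hyperfinite II₁ factor. The interpolated free group factors $L(\mathbf F_r)$, $1<r\le\infty$, of [6, 19] satisfy
$$pL(\mathbf F_r)p\cong L\bigl(\mathbf F_{1+(r-1)/\tau(p)^2}\bigr). \tag{1}$$
Dykema [5] proved that, for every separable hyperfinite $N\ne\mathbf C$,
$$R*N\cong L(\mathbf F_{1+\operatorname{fdim}N}). \tag{2}$$
His method is to approximate by finite dimensional subalgebras and cut down by their minimal projections, under which free group factors appear. This is the idea we borrow. It shows that a finite dimensional subalgebra of $R$ has a nonamenable relative commutant in $R*N$. By contrast, a nonamenable subfactor of $P$ has its whole relative commutant in $P*N$ inside $P$.

We show that ultrapowers detect this difference. **If $P\equiv R$ and $N\neq\mathbf C$ is separable and hyperfinite, then**
$$P*N\equiv R*N\quad\text{if and only if}\quad P\text{ is amenable}. \tag{3}$$
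Thus free products do not preserve elementary equivalence. Neither do tensor products, since we prove
$$L(\mathbf F_\infty)^\omega\,\bar\otimes\,R\ \not\equiv\ L(\mathbf F_\infty)\,\bar\otimes\,R. \tag{4}$$
We also show that **a tensor product of $m$ free group factors is not elementarily equivalent to any tensor product of more than $m$ II₁ factors**. In particular, every factor elementarily equivalent to $L(\mathbf F_2)$ is prime, and $L(\mathbf F_2)\not\equiv L(\mathbf F_2\times\mathbf F_2)$. With isomorphism in place of elementary equivalence, these statements are due to Ge [9] and to Ozawa and Popa [15].

The main tool is a version for ultrapowers of Ozawa's solidity theorem [14]. The closest earlier work is [16], which brought deformation/rigidity methods into this subject. Our deformation, and its use together with spectral gap and doubling, come from Popa's proof of solidity [18]. The deformation is discontinuous on the ultrapower, so we measure its effect modulo unitary conjugacy and choose a separate stopping time in each coordinate. We use neither property (T) nor the recently announced isomorphism of the free group factors [13].

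There are five sections. In §1 we study subalgebras of an ultrapower that have finite dimensional coordinates; in §2 we prove the solidity theorem; in §3 we treat free products; in §4 we treat tensor products; in §5 we record consequences for group factors.

## §1. Notation and small corners.

All von Neumann algebras, other than algebras of operators on auxiliary Hilbert spaces, carry a faithful normal tracial state $\tau$, and embeddings preserve it. A *tuple* is a finite tuple of unitaries, and we write $\|[a,\xi]\|^2=\sum_i\|a_i\xi-\xi a_i\|^2$.

We let $\mathcal U$ be a countably incomplete ultrafilter and write $\mathbf M=M^{\mathcal U}$. The letter $k$ runs over the index set, and limits in $k$ are taken along $\mathcal U$. There are numbers $\epsilon_k>0$ tending to $0$, so the usual diagonal arguments apply. The symbol $\omega$ denotes a free ultrafilter on $\mathbf N$. We use the following known facts.

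**(F1)** Elementarily equivalent algebras have isomorphic ultrapowers (Keisler–Shelah; see [1]). An iterated ultrapower is an ultrapower. Hence one countably incomplete $\mathcal U$ can be chosen to serve for any finite number of equivalent pairs.

**(F2)** Let $M$ be a II₁ factor. Unitaries of $\mathbf M$ lift to unitaries, and every projection of $\mathbf M$ is unitarily conjugate to one in $M$. Every finite dimensional tracial algebra embeds in $M$, uniquely up to unitary conjugacy.

**(F3)** For a tuple $a$ in $M$, put
$$\kappa(a)=\inf\{\|[a,\xi]\| : \xi\in L^2M\otimes L^2M,\ \|\xi\|=1\}.$$
This number depends only on the $*$-distribution of $a$. It is unchanged if the coarse bimodule $L^2M\otimes L^2M$ is replaced by a multiple. It is positive for two free Haar unitaries. Every nonamenable II₁ factor contains a tuple with $\kappa(a)>0$ [4, Theorem 5.1].

**(F4)** Call a tuple $a$ in $M$ *expanding*, with constant $\gamma>0$, if $\|[a,x]\|_2\ge\gamma\|x-\tau(x)\|_2$ for all $x\in M$. Expanding in an orthonormal basis of $L^2Q$ then gives, for every $Q$,
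$$\|[a,x]\|_2\ge\gamma\|x-E_Q(x)\|_2\qquad(x\in M\bar\otimes Q).$$
A II₁ factor has an expanding tuple exactly when it does not have property $\Gamma$ [4, Theorem 2.1]. The factors $L(\mathbf F_r)$ have expanding tuples, and two of the free generators form one in $L(\mathbf F_\infty)$. For all large $l$, the matrix algebra $M_l$ has an expanding tuple whose length and constant do not depend on $l$ [12].

Until Lemma 1.5, $M$ is a II₁ factor with separable predual.

**Definition 1.1.** Let $A\subset\mathbf M$ be a finitely generated von Neumann subalgebra with unit $p\neq0$. A *small corner* of $A$ is an algebra $Aq$, where $q\in A'\cap p\mathbf Mp$ is a nonzero projection, such that
$$Aq\subset\prod\nolimits_{\mathcal U}B_k$$
for some finite dimensional subalgebras $B_k\subset M$ whose units $q_k$ represent $q$.

This notion refers to the presentation of $\mathbf M$ as an ultrapower of $M$. Having a small corner is invariant under unitary conjugacy and passes to subalgebras with the same unit.

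**Lemma 1.2.**

*(i) If $Aq$ is a small corner, there is a unitary $w\in q\mathbf Mq$ such that $wAqw^*$ commutes with $A$.*

*(ii) If $Aq$ is a small corner, $M=M_0\bar\otimes R$, and $x$ is a tuple in $\mathbf M$, there is a unitary $w\in\mathbf M$ such that $wAqw^*$ commutes with $x$.*

*(iii) If $b=(b_k)$, where $b_k$ is a tuple in $p_kMp_k$ and $\inf_k\kappa(b_k)>0$, then $W^*(b)$ has no small corner.*

*Proof.* (i) The algebra $B_k'\cap q_kMq_k$ is a finite direct sum of II₁ factors, so it contains a unital copy of $B_k$. By (F2), this copy is conjugate to $B_k$ in $q_kMq_k$.

(ii) Choose the representatives $x_k$ in $M_0\otimes M_{l_k}$, where $M_{l_k}\subset R$, and conjugate $B_k$ into $M_{l_k}'\cap R$.

(iii) Suppose that $W^*(b)q$ is a small corner, with $q_k\le p_k$. The bimodule $L^2(p_kMq_k)\otimes_{B_k}L^2(q_kMp_k)$ is contained in a multiple of the coarse bimodule of $p_kMp_k$. Its vector $\zeta_k=q_k\otimes q_k$ commutes with $B_k$, and both $\|y\zeta_k\|$ and $\|\zeta_ky\|$ are at most $\|y\|_2$. Hence $\|[b_k,\zeta_k]\|\to0$. Since $\|\zeta_k\|^2\to\tau(q)>0$, this contradicts the bound on $\kappa(b_k)$. ∎

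The next proposition is the form in which we use the method of [5].

**Proposition 1.3.** *Let $M=L(\mathbf F_r)$ and let $Aq$ be a small corner. There is a tuple $b$ in $q\mathbf Mq$, commuting with $A$, such that $W^*(b)$ has no small corner.*

*Proof.* Choose a minimal projection $e_i$ in each simple summand of $B_k$. Then
$$B_k'\cap q_kMq_k\cong\bigoplus_ie_iMe_i.$$
By (1), each summand has the form $M_d\otimes L(\mathbf F_s)$ with $s\geq3$, so it contains two free Haar unitaries. Their direct sums form a pair $b_k$ of free Haar unitaries in $q_kMq_k$. Now apply (F3) and 1.2(iii). ∎

Call an $M$-bimodule $\mathcal K$ *amenable* if the left action of $M$ lies in an injective von Neumann algebra that commutes with the right action. Multiples of the coarse bimodule are amenable. The following criterion adapts the proofs of Connes [4] and Haagerup [11] that injectivity implies hyperfiniteness.

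**Proposition 1.4.** *Let $a=(a_k)$ be a tuple in $\mathbf M$, and let $\xi_k$ be vectors in an amenable $M$-bimodule $\mathcal K$ such that*
$$\|x\xi_k\|\le\|x\|_2\quad(x\in M),\qquad\lim\|\xi_k\|>0,\qquad\lim\|[a_k,\xi_k]\|=0.$$
*Then $W^*(a)$ has a small corner.*

*Proof.* By injectivity, the left action extends to a unital completely positive map $\Psi:B(L^2M)\to B(\mathcal K)$ whose range commutes with the right action. Put $\varphi_k=\langle\Psi(\cdot)\xi_k,\xi_k\rangle$. As $\Psi$ is $M$-bimodular, $\|[a_{k,i},\varphi_k]\|\to0$ for each $i$.

Write $\varphi_k|_M=\tau(h_k\,\cdot)$, with $0\le h_k\le1$. Then $h=(h_k)$ is nonzero and commutes with $a$. Choose $c>0$ such that $q=1_{[c,1]}(h)\ne0$. After a unitary conjugation we may suppose that $q\in M$. Let $Q=qMq$, with its normalized trace $\tau_Q$, and let $\mathcal H=qL^2M$. Lift $u=aq$ to tuples $u_k$ in $Q$, and lift $h^{-1/2}q$ to a bounded family $g_k\in Q$.

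Since $h^{-1/2}q$ commutes with $a$, the Cauchy–Schwarz inequality shows that the functionals $\psi_k=\tau(q)^{-1}\varphi_k(g_k^*\cdot g_k)$ on $B(\mathcal H)$ satisfy
$$\|[u_{k,i},\psi_k]\|\to0,\qquad\|\psi_k|_Q-\tau_Q\|\to0.$$
Normal states are weak-$*$ dense in the states. Day's convexity argument therefore gives positive finite rank operators $T_k$ of trace one with
$$\|[u_{k,i},T_k]\|_1\to0,\qquad\|\operatorname{Tr}(T_k\,\cdot)|_Q-\tau_Q\|\to0. \tag{5}$$
Let $\widehat Q=Q*L(\mathbf F_\infty)$, and let $E$ be the expectation of $\widehat Q^{\mathcal U}$ onto $\mathbf Q$.

**Claim 1.4a.** *There are finite dimensional unital subalgebras $B_k\subset Q$, a tuple $v$ in $\prod_{\mathcal U}B_k$, and $y\in\widehat Q^{\mathcal U}$ such that*
$$u_iy=yv_i,\qquad E(yy^*)=E(y^*y)=1.$$

*Indeed.* We suppress $k$. Write
$$T=\int_0^\infty1_{(s,\infty)}(T)\,ds=\sum_j\lambda_jP_j,$$
a finite sum over nonzero spectral projections. The Powers–Størmer inequality and Connes' integral inequality for spectral projections [4, §1] give
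$$\sum_j\lambda_j\|[u_i,P_j]\|_{HS}^2\le2\|[u_i,T]\|_1^{1/2}.$$
Give $B=\bigoplus_jB(P_j\mathcal H)$ the tracial state $\sum_j\lambda_j\operatorname{Tr}$, and embed it in $Q$. Let $v_i=\bigoplus_jv_{ij}$, where $v_{ij}$ is a unitary polar part of $P_ju_iP_j$. Then
$$\|u_iP_j-v_{ij}\|_{HS}^2=2\operatorname{Tr}(P_j-|P_ju_iP_j|)\le2\|[u_i,P_j]\|_{HS}^2.$$

Consider the vector $\zeta=(\bigoplus_j\lambda_j^{1/2}P_j)\otimes1$ in the $Q$-bimodule
$$\Bigl(\bigoplus_jHS(P_j\mathcal H,\mathcal H)\Bigr)\otimes_BL^2Q.$$
Since $B$ is finite dimensional, this bimodule is contained in a countable multiple of the coarse one. We have $\|u_i\zeta-\zeta v_i\|\to0$. The right vector state of $\zeta$ is $\tau_Q$. By (5), its left vector state is $\tau_Q(d\,\cdot)$ with $\|d-1\|_1\to0$.

Replace $\zeta$ by $1_{[0,2]}(d)\zeta$. The square of the norm of the change is at most $2\|d-1\|_1$, and both vector functionals are now at most $2\tau_Q$.

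Let $(s_n)$ be a standard semicircular family generating $L(\mathbf F_\infty)$. Sending $x\otimes x'$ in the $n$-th copy of the coarse bimodule to $xs_nx'$ defines an isometric bimodule map into $L^2\widehat Q$. The image $y_k$ of $\zeta$ is the sum of a creation and an annihilation operator [21], each of norm at most $\sqrt2$. Thus $y=(y_k)$ is a bounded family with the required properties. This proves the claim.

Let $D$ be the relative commutant of the unitaries $\operatorname{diag}(u_i,v_i)$ in $M_2(\mathbf Q)$, and let $z=\operatorname{diag}(z_1,z_2)$ be a central projection of $D$.

By Popa's theorem [17], $Q^\omega$ contains a Haar unitary free from $Q$. Hence $\widehat Q$ embeds in $Q^\omega$ by a map that fixes $Q$. Applying this in each coordinate, we find $y'\in\mathbf Q$ with
$$u_iy'=y'v_i,\qquad\|z_1y'-y'z_2\|_2=\|z_1y-yz_2\|_2.$$
Since $y'e_{12}\in D$, the left side of the last equation is zero. Therefore
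$$\tau_Q(z_1)=\|z_1y\|_2^2=\|yz_2\|_2^2=\tau_Q(z_2).$$
So $e_{11}$ and $e_{22}$ have the same center-valued trace in $D$, and are equivalent there. This gives a unitary $w\in\mathbf Q$ with $u=wvw^*$. Thus $W^*(a)q\subset\prod_{\mathcal U}w_kB_kw_k^*$. ∎

**Lemma 1.5.** *Let $N_1,N_2\subset N$, and suppose that $L^2N$ is a multiple of $L^2N_1\otimes L^2N_2$ as an $N_1$–$N_2$-bimodule. Let $a$ be a tuple in $N_1$ with $\kappa(a)>0$. If $y\in N^{\mathcal U}$ and $c_i\in N_2^{\mathcal U}$ satisfy $a_iy=yc_i$ and $a_i^*y=yc_i^*$ for all $i$, then $y=0$.*

*Proof.* Regard the representatives of $y$ as Hilbert–Schmidt operators $Y_k$ with range in $L^2N_1$. The two relations give $\|[a_i,Y_kY_k^*]\|_1\to0$. By the Powers–Størmer inequality, $\|[a_i,(Y_kY_k^*)^{1/2}]\|_{HS}\to0$. Since $\kappa(a)>0$, it follows that $\|Y_k\|_{HS}\to0$. ∎

## §2. Commuting subalgebras.

For a real Hilbert space $H$, let $\Phi(H)$ be Voiculescu's free Gaussian algebra [22]. Fix a separable $H$ of dimension at least $2$ and a finite factor $K$. Put
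$$S=\Phi(H\otimes\ell^2)\bar\otimes K,\qquad S_L=\Phi(H\otimes L)\bar\otimes K\quad(L\subset\ell^2).$$
Each unit vector $f\in\ell^2$ gives an embedding $j_f:\Phi(H)\bar\otimes K\to S$. Each orthogonal transformation $O$ of $\ell^2$ gives an automorphism of $S$ that carries $j_f$ to $j_{Of}$.

Fix a unit vector $e$, and identify $\Phi(H)\bar\otimes K$ with its image under $j_e$. For a nonzero projection $p$ of this algebra, let
$$M=p\bigl(\Phi(H)\bar\otimes K\bigr)p\ \subset\ \widetilde M=pSp. \tag{6}$$
Call a finitely generated unital subalgebra $A\subset\mathbf M$ *anchored* if $A'\cap\widetilde{\mathbf M}\subset\mathbf M$.

**Theorem 2.1.** *Let $A_1,A_2\subset\mathbf M$ be commuting, finitely generated unital subalgebras such that $(A_1\vee A_2)'\cap\mathbf M$ is a factor. Then they are not both anchored.*

*Proof.* Suppose that both are anchored. Scale the trace of $S$ so that $\tau(p)=1$, and let $E$ be the expectation of $\widetilde{\mathbf M}$ onto $\mathbf M$. Let $A=A_1\vee A_2$, let $a^1,a^2$ be tuples generating $A_1,A_2$, and lift $x=(a^1,a^2)$ to tuples $x_k$ in $M$.

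By a diagonal argument, there is $\eta_0>0$ such that, for contractions $y\in\widetilde{\mathbf M}$ and $i=1,2$,
$$\|[a^i,y]\|_2\le2\eta_0\quad\Longrightarrow\quad\|y-E(y)\|_2\le\tfrac14. \tag{7}$$

For unit vectors $f,g$, define
$$d_k(f,g)=\inf\bigl\{\|j_f(x_k)-wj_g(x_k)w^*\|_2 : w\in U(S),\ wj_g(p)w^*=j_f(p)\bigr\}.$$
This is a pseudometric, invariant under orthogonal transformations. It is continuous, because $g\mapsto j_g(y)$ is $\|\cdot\|_2$-continuous and nearby equivalent projections are conjugate by a unitary near $1$. We may therefore write $d_k(f,g)=d_k(\rho)$, where $\rho=\langle f,g\rangle$. The function $d_k$ is continuous and $d_k(1)=0$.

If $0\le\rho\le1$, the vector $\rho^2(f+g)/(1+\rho)$ has norm at most $1$. Adding a vector orthogonal to $f$ and $g$, we get a unit vector whose inner product with each of them is $\rho^2$. The triangle inequality gives
$$d_k(\rho)\le2d_k(\rho^2). \tag{8}$$

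**Claim 2.1a.** $\lim d_k(0)>0$.

*Indeed.* Otherwise, for a unit vector $f\perp e$, there is a unitary $w=(w_k)\in S^{\mathcal U}$ with $yw=wj_f(y)$ for all $y\in A$. We may take $w_k\in S_{L_k}$, where $L_k$ is finite dimensional and contains $e$ and $f$.

Choose a Haar unitary $u_k\in\Phi(H\otimes L_k^\perp)$. By freeness, there is an embedding $\gamma_k:S_{L_k}\to S$ that fixes $S_{L_k\ominus\mathbf Rf}$ and equals $\operatorname{Ad}u_k$ on $S_{\mathbf Rf}$. Put $v=(\gamma_k(w_k)u_kw_k^*)$. For $y\in A$ we have
$$yv=\gamma(yw)uw^*=\gamma(w)uj_f(y)w^*=vy.$$
Thus $pv$ is a nonzero element of $A'\cap\widetilde{\mathbf M}$.

The algebra $S_{L_k}\vee W^*(u_k)$ has an automorphism that fixes $S_{L_k}$ and sends $u_k$ to $-u_k$. It fixes the range of $\gamma_k$. These automorphisms fix $\mathbf M$ and send $pv$ to $-pv$. Hence $pv\notin\mathbf M$, although $A$ is anchored. This proves the claim.

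**Claim 2.1b.** *If $\rho_k\in[0,1]$ and $\lim d_k(\rho_k)\le\eta_0$, then $\lim d_k(\rho_k^2)=0$.*

*Indeed.* Choose unit vectors $f_k$ with $\langle e,f_k\rangle=\rho_k$. There are unitaries $w_k\in S$ such that the embedding $\theta=(\operatorname{Ad}w_k\circ j_{f_k})$ of $\mathbf M$ satisfies
$$\theta(p)=p,\qquad\|\theta(x)-x\|_2\le\eta_0.$$
Again we may take $w_k\in S_{L_k}$, with $L_k$ finite dimensional and containing $e$ and $f_k$.

If $u\in U(A_2)$, then $\theta(u)$ commutes with $\theta(a^1)$, so $\|[a^1,\theta(u)]\|_2\le2\eta_0$. By (7), $\theta(u)$ is within $1/4$ of the unit ball of $\mathbf M$. The same holds for $u\in U(A_1)$. So, for $u$ in the group $G=U(A_1)U(A_2)$, the unitary $\theta(u)$ is within $1/2$ of $\mathbf M$. That is,
$$\|E(\theta(u))\|_2^2\ge\tfrac34\qquad(u\in G). \tag{9}$$

Let $O_k$ be an orthogonal transformation that fixes $e$ and maps $L_k\ominus\mathbf Re$ into $L_k^\perp$. Let $\beta$ be the corresponding automorphism of $S^{\mathcal U}$. The compression of $O_k$ to $L_k$ is the projection onto $\mathbf Re$. By second quantization and (9),
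$$\tau\bigl(\theta(u)\,\beta\theta(u)^*\bigr)=\|E(\theta(u))\|_2^2\ge\tfrac34\qquad(u\in G).$$
Let $y$ be the element of least $2$-norm in the closed convex hull of $\{\theta(u)\beta\theta(u)^*:u\in G\}$. Then $y\neq0$, and uniqueness gives $\theta(u)y=y\,\beta\theta(u)$ for $u\in G$, hence for all $u\in A$.

Let $D$ be the relative commutant of $(\theta\oplus\beta\theta)(A)$ in $M_2(\widetilde{\mathbf M})$. Both $\theta$ and $\beta\theta$ extend to automorphisms of $\widetilde{\mathbf M}$. So the two diagonal corners of $D$ are isomorphic to
$$A'\cap\widetilde{\mathbf M}=A'\cap\mathbf M,$$
which is a factor. They are linked by $ye_{12}\ne0$. Hence $D$ is a factor, and $e_{11}$ and $e_{22}$ are equivalent in $D$.

Thus $\theta|_A$ and $\beta\theta|_A$ are unitarily conjugate, which gives $\lim d_k(f_k,O_kf_k)=0$. Since $\langle f_k,O_kf_k\rangle=\rho_k^2$, the claim follows.

Now fix $\eta$ with $0<\eta<\min(\eta_0,\lim d_k(0))$. By the intermediate value theorem, for $\mathcal U$-almost every $k$ there is $\rho_k\in[0,1]$ with $d_k(\rho_k)=\eta$. By (8) and Claim 2.1b,
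$$\eta\le2\lim d_k(\rho_k^2)=0,$$
a contradiction. ∎

**Theorem 2.2.** *Let $M$ be $L(\mathbf F_r)$ or $L(\mathbf F_r)\bar\otimes R$, and let $q\in\mathbf M$ be a nonzero projection. Let $A_1,A_2$ be commuting, finitely generated subalgebras with unit $q$, such that $(A_1\vee A_2)'\cap q\mathbf Mq$ is a factor. Then $A_1$ or $A_2$ has a small corner.*

*Proof.* By (F2) and (1), we may assume that $q=1$ and that $M$ has the form (6), with $K$ a matrix algebra or $R$. As a bimodule over $\Phi(H)\bar\otimes K$, the space $L^2S\ominus L^2S_{\mathbf Re}$ is a multiple of
$$L^2\Phi(H)\otimes L^2\Phi(H)\otimes L^2K.$$
The left action lies in the injective algebra $B(L^2\Phi(H))\bar\otimes1\bar\otimes K$, which commutes with the right action. Cutting down by $p$, we see that $L^2\widetilde M\ominus L^2M$ is amenable.

By 2.1, some $A_i$ commutes with a nonzero contraction $y\in\widetilde{\mathbf M}$ with $E(y)=0$. Represent $y/2$ by contractions in $\widetilde M\ominus M$, and apply 1.4. ∎

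**Remark 2.3.** One cannot conclude that $A_1$ or $A_2$ is amenable, as the tuples constructed in 4.2 show. We do not know whether the hypothesis on the relative commutant can be dropped. It is verified in each application below.

## §3. Free products.

Recall that $L^2(P*N)\ominus L^2P$ is a multiple of the coarse $P$-bimodule. So if $q\in P$ is a projection and $a$ is a tuple in $qPq$ with $\kappa(a)>0$, then
$$a'\cap q(P*N)^{\mathcal U}q\subset P^{\mathcal U}. \tag{10}$$

**Theorem 3.1.** *Let $P$ be a nonamenable II₁ factor with $P\equiv R$, and let $N$ be any tracial von Neumann algebra. Then $P*N\not\equiv L(\mathbf F_r)$ for all $1<r\le\infty$.*

*Proof.* Suppose that $P*N\equiv M=L(\mathbf F_r)$. By (F1), choose $\mathcal U$ so that $\mathbf P\cong R^{\mathcal U}$ and $(P*N)^{\mathcal U}\cong\mathbf M$. Identify the last two algebras. Small corners are taken with respect to $M$.

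**Claim 3.1a.** *If $q\in\mathbf P$ is a nonzero projection and $b$ is a tuple in $q\mathbf Pq$, then $W^*(b)$ has a small corner.*

*Indeed.* Conjugating in $\mathbf P$, we may assume that $q\in P$. The factor $qPq$ is nonamenable, so it contains a tuple $a$ with $\kappa(a)>0$.

Identify $q\mathbf Pq$ with $R^{\mathcal U}$, and represent $(a,b)$ by tuples in large matrix subfactors $M_{l_k}\subset R$. Write
$$R=M_{l_k}\otimes M_{l_k}\otimes R_k,$$
with the given subfactor in the first place. By (F4), choose uniformly expanding tuples $c_k$ and $c_k'$ in the first and second tensor factors. Put $A_1=W^*(a,b,c)$ and $A_2=W^*(c')$.

These algebras commute. Their joint relative commutant in $q\mathbf Pq$ is the factor $\prod_{\mathcal U}R_k$. By (10), this is also their joint relative commutant in $q\mathbf Mq$. By 2.2, one of them has a small corner.

The same argument applies with $A_2$ replaced by $wA_1w^*$, where $w_k$ is the flip of the two matrix factors and $c_k'=w_kc_kw_k^*$. With this choice $A_1$ and $A_2$ are conjugate. Hence $A_1$ has a small corner, and so does $W^*(b)$. This proves the claim.

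Now take a tuple $a$ in $P$ with $\kappa(a)>0$. By the claim, it has a small corner $W^*(a)q$. By 1.3, there is a tuple $b$ in $q\mathbf Mq$ that commutes with $a$ and generates an algebra with no small corner. By (10), both $q$ and $b$ lie in $\mathbf P$. This contradicts the claim. ∎

**Corollary 3.2.** *Let $P\equiv R$, and let $N\ne\mathbf C$ be hyperfinite with separable predual. Then $P*N\equiv R*N$ if and only if $P$ is amenable. In particular, free products of separable II₁ factors do not preserve elementary equivalence.*

*Proof.* If $P$ is nonamenable, apply (2) and 3.1. If $P$ is amenable and separable, then $P\cong R$ by [4]. If $P$ is amenable and nonseparable, the Löwenheim–Skolem chain argument gives a separable II₁ subfactor $P_0\subset P$ such that $P_0*N$ is an elementary subalgebra of $P*N$. Again $P_0\cong R$.

For the last assertion, let $P$ be a separable elementary subfactor of $R^\omega$ containing a copy of $L(\mathbf F_2)$. Then $P\equiv R$ and $P*R\not\equiv R*R$. ∎

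**Proposition 3.3.** *Let $N_1,N_2$ be II₁ factors without property $\Gamma$. Then $(N_1\bar\otimes N_2)*N\not\equiv L(\mathbf F_r)$ for all $N$ and $r$.*

*Proof.* Otherwise, identify the two ultrapowers. Choose expanding tuples $a^i$ in $N_i$ with $\kappa(a^i)>0$. By (10) and (F4), their relative commutants are $N_2^{\mathcal U}$ and $N_1^{\mathcal U}$, and their joint relative commutant is $\mathbf C$.

By 2.2, we may suppose that $W^*(a^1)q$ is a small corner. The unitary $w$ of 1.2(i) satisfies $c_i=wa_i^1w^*\in N_2^{\mathcal U}$. The $L^2$-space of the free product is a multiple of $L^2N_1\otimes L^2N_2$. So 1.5 applies to $y=w^*$ and gives $w=0$, a contradiction. ∎

## §4. Tensor products.

**Theorem 4.1.** *Let $F_1,\dots,F_m$ be interpolated free group factors and let $N_1,\dots,N_n$ be II₁ factors. If*
$$F_1\bar\otimes\cdots\bar\otimes F_m\equiv N_1\bar\otimes\cdots\bar\otimes N_n,$$
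*then $n\le m$. In particular, every II₁ factor elementarily equivalent to a free group factor is prime.*

*Proof.* Call the two sides $M$ and $N$, identify $\mathbf M$ with $N^{\mathcal U}$, and suppose that $n>m$.

By (F4), $\mathbf M$ contains a tuple with trivial relative commutant. Hence $N$ does not have property $\Gamma$, and neither does any $N_j$. Choose expanding tuples $a^j$ in $N_j$ with $\kappa(a^j)>0$. For each $J\subset\{1,\dots,n\}$, (F4) gives
$$\{a^j:j\in J\}'\cap\mathbf M=\Bigl(\overline{\bigotimes}_{j\notin J}N_j\Bigr)^{\mathcal U}, \tag{11}$$
which is a factor.

Write $F_i\subset\widetilde F_i$ as in (6), with $K$ a matrix algebra. Let $\widetilde M_i$ be obtained from $M$ by replacing $F_i$ with $\widetilde F_i$. The inclusion $M\subset\widetilde M_i$ again has the form (6). By 2.1 and (11), for each $i$ at most one of the algebras $W^*(a^j)$ is anchored in $\widetilde M_i^{\mathcal U}$.

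Since $n>m$, some $A=W^*(a^j)$ is anchored for no $i$. So there are nonzero elements $y_i\in A'\cap\widetilde M_i^{\mathcal U}$ with $E_{\mathbf M}(y_i)=0$.

We work in $(\widetilde F_1\bar\otimes\cdots\bar\otimes\widetilde F_m)^{\mathcal U}$ and choose unitaries $u_i\in A'\cap\mathbf M$ so that
$$y=y_1u_1y_2\cdots u_{m-1}y_m\ne0.$$
To do this, suppose that $t=y_1u_1\cdots y_i$ is nonzero. The elements $t$ and $y_{i+1}$ involve different enlarged tensor factors. Hence, for $u\in U(\mathbf M)$,
$$\|tuy_{i+1}\|_2^2=\tau\bigl(E_{\mathbf M}(t^*t)\,u\,E_{\mathbf M}(y_{i+1}y_{i+1}^*)\,u^*\bigr).$$
Both expectations are nonzero positive elements of the factor $A'\cap\mathbf M$. So some unitary of that factor makes this expression positive.

The element $y$ commutes with $A$. For each $i$, it is annihilated by the expectation that replaces $\widetilde F_i$ with $F_i$. It therefore has bounded representatives in
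$$\bigotimes_i\bigl(L^2\widetilde F_i\ominus L^2F_i\bigr),$$
which is a multiple of the coarse $M$-bimodule. By 1.4, $A$ has a small corner $Aq$.

By 1.2(i) and (11), a unitary $w\in q\mathbf Mq$ conjugates $Aq$ into $(\overline{\bigotimes}_{l\ne j}N_l)^{\mathcal U}$. Since $\kappa(a^j)>0$, Lemma 1.5 gives $w^*=0$, a contradiction. ∎

**Theorem 4.2.** *Let $F=L(\mathbf F_\infty)$. Then $F^\omega\bar\otimes R\not\equiv F\bar\otimes R$. There is also a separable $P\equiv F$ with $P\bar\otimes R\not\equiv F\bar\otimes R$.*

*Proof.* By (1), for each $l$ we may write $F=M_l\otimes F^{(l)}$ with $F^{(l)}\cong F$. Let $b_l$ consist of two of the free generators of $F^{(l)}$. Let $c_l$ consist of a uniformly expanding tuple in $M_l$, together with two unitaries of $M_l$ that converge in $*$-distribution to free Haar unitaries [22].

The tuples $b=(b_l)$ and $c=(c_l)$ in $F^\omega$ commute, and $\kappa(b),\kappa(c)>0$. By (F4), the tuples $(b_l,c_l)$ are uniformly expanding in $F$, so $(b,c)$ is expanding in $F^\omega$. Let $P$ be $F^\omega$, or any separable elementary subfactor containing $b$ and $c$.

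Suppose that $(P\bar\otimes R)^{\mathcal U}=\mathbf M$, where $M=F\bar\otimes R$. By (F4), the relative commutant of $(b,c)$ is the factor $(1\otimes R)^{\mathcal U}\subset(P\bar\otimes R)^{\mathcal U}$. By 2.2, one of the two tuples, call it $a$, has a small corner $W^*(a)q$ with respect to $M$.

By 1.2(ii), there is a unitary $w$ such that $wW^*(a)qw^*$ commutes with $(b,c)$, and so lies in $(1\otimes R)^{\mathcal U}$. Apply 1.5 with $N_1=P$, $N_2=R$ and $y=qw^*$. It gives $q=0$, a contradiction. ∎

## §5. Group algebras.

Since $L(G\times H)=L(G)\bar\otimes L(H)$, Theorem 4.1 has the following consequence.

**Corollary 5.1.** *If $G$ and $H$ are infinite groups with infinite conjugacy classes, then $L(G\times H)\not\equiv L(\mathbf F_n)$ for $2\le n\le\infty$. The factors*
$$L(\mathbf F_2),\quad L(\mathbf F_2\times\mathbf F_2),\quad L(\mathbf F_2\times\mathbf F_2\times\mathbf F_2),\quad\dots$$
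*have pairwise nonisomorphic ultrapowers, for all choices of ultrafilters.*

Proposition 3.3 shows that adding a free factor does not remove the obstruction.

**Corollary 5.2.** *For every group $\Lambda$ and $2\le n\le\infty$, we have $L((\mathbf F_2\times\mathbf F_2)*\Lambda)\not\equiv L(\mathbf F_n)$.*
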